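\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{strat}[theorem]{Strategy}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hmf}{hmf}
\DeclareMathOperator{\HMF}{HMF}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Db}{D^b}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\LG}{\mathcal{LG}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ks}{k^{\mathrm{stab}}}
\newcommand{\lto}{\longrightarrow}
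\newcommand{\dR}{\mathbf{R}}
\newcommand{\dL}{\mathbf{L}}

\begin{document}

\title{Uniform generation for matrix factorisations\\ and coherent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cut operation describes a composite of matrix factorisations by a finite amount of data, which grows with the Milnor number. We show that the number of cones needed to build matrix factorisations does not grow in this way. More generally, for every commutative algebra with $n$ generators over a perfect field, the bounded derived category has Rouquier dimension less than $2n(2n+3)$. For a hypersurface the dimension is at most $2n+2$. This has the right order of growth for singularity categories, and for plane curves we find the exact value. We also prove a sharp bound for the generation time of the residue field.
\end{abstract}

\tableofcontents

\section{Introduction}

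In the bicategory $\LG_k$ of Landau-Ginzburg models, composing two matrix factorisations produces one of infinite rank. Murfet \cite{cut}, building on work with Dyckerhoff \cite{push}, replaces the composite $Y \circ X$ by the cut
\[
Y \,|\, X = Y \otimes_{k[y]} J_V \otimes_{k[y]} X\,,
\]
a finite rank object which contains $Y \circ X$ as a direct summand. Here $J_V$ is the Jacobi algebra of the intermediate potential, so the model gets larger as the singularity gets worse. This paper asks how much of that growth is intrinsic.

There is a measure of size which does not depend on a choice of model. The \emph{Rouquier dimension} of a triangulated category is the least $d$ such that every object can be built from one fixed object with $d$ cones, when sums, shifts and summands are free of charge \cite{rouquier}. For a potential $W$ in $n$ variables, every matrix factorisation $X$ is a summand of $X \otimes J_W$, which can be filtered by powers of the maximal ideal. This is the mechanism behind the bound $2\lambda - 1$ of Ballard, Favero and Katzarkov \cite{bfk}, where $\lambda$ is the Loewy length of the Tjurina algebra. For fixed $n$ the number $\lambda$ can be arbitrarily large.

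The situation for other singular schemes is similar. The category $\Db(X)$ of bounded complexes of coherent sheaves has finite dimension whenever $X$ is separated and of finite type over a perfect field \cite[Theorem 7.38]{rouquier}; see \cite{it,aoki} for generalisations. The dimension is at most $2 \dim X$ when $X$ is smooth and quasi-projective, and this passes to rational singularities by descent (compare \cite{lank}). Outside special classes, the explicit bounds known to us depend on how singular $X$ is. They involve the Loewy length for artinian rings \cite{rouquier}, the Loewy length or multiplicity of an annihilating ideal for isolated singularities \cite{dt}, and the length of a chain of partial normalisations for curves \cite{bdg}.

Our main theorem removes this dependence.

\begin{theorem}\label{thm:main}
Let $k$ be a perfect field and $M$ a smooth irreducible quasi-projective variety of dimension $n \ge 1$, which is affine if $\operatorname{char} k > 0$. Let $X \subseteq M$ be any closed subscheme. Then
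\[
\dim \Db(X) < 2n(2n+3)\,.
\]
If $X$ is an effective Cartier divisor then $\dim \Db(X) \le 2n+2$. If $X$ is defined by a regular sequence of $c$ functions on $M$ then $\dim \Db(X) \le 2(n+c)$.
\end{theorem}

The scheme $X$ need not be reduced, and nothing is assumed about the degrees or the number of its equations.

Here is the idea. After an alteration $Y \to M$ the ideal of $X$ becomes the ideal of a normal crossings divisor $E$, whose multiplicities may be enormous. The derived pullback of a sheaf on $X$ has at most $n$ cohomology sheaves, and each of them lives on $E$. The category $\Db(E)$ is in turn dominated by the derived category of a smooth variety of dimension $n+1$. The multiplicities of $E$ determine how many blow-ups are needed to construct that variety, but they do not affect its dimension.

The individual tools are known. Adding a variable to pass from a divisor to a space with better singularities goes back to Kn\"orrer and, in the form used here, to Orlov \cite{orlov2}. Descent of generators along split morphisms is studied by Lank \cite{lank}. Kuznetsov and Lunts \cite{kl} construct categorical resolutions of arbitrary schemes in characteristic zero, but the number of their components depends on the singularities. The point of this paper is that the tools can be combined so that only $n$ survives in the estimate.

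The paper is organised as follows. Section \ref{sec:background} collects the results that we cite. Section \ref{sec:upper} proves Theorem \ref{thm:main}, and Section \ref{sec:mf} proves the results on matrix factorisations which we now describe.

\subsection{Applications}

\subsubsection{Isolated hypersurface singularities}

Let $k$ be algebraically closed of characteristic zero. Let $R = k[[x_1,\ldots,x_n]]$ with maximal ideal $\m$, and let $W \in R$ have an isolated critical point and multiplicity $D \ge 2$.

\begin{theorem}\label{thm:mf}
We have
\[
\min\big( n, \lfloor D/2 \rfloor \big) - 1 \;\le\; \dim \hmf(R,W) \;\le\; 2n+2\,.
\]
If $n = 2$, the dimension is $0$ when $W$ is simple and $1$ otherwise.
\end{theorem}

So for $D \ge 2n$ the dimension lies between $n-1$ and $2n+2$, whatever the Milnor number. The usual generator $\ks$, the stabilisation of the residue field, does not achieve this. For it we prove the following.

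\begin{theorem}\label{thm:residue}
Let $\sigma$ be the largest integer with $\m^\sigma \not\subseteq (\partial_1 W, \ldots, \partial_n W)$, and set
\[
\ell = \big\lfloor \sigma - \tfrac{1}{2} n(D-2) \big\rfloor\,.
\]
Every object of $\hmf(R,W)$ can be built from $\ks$ with $\ell$ cones, and $\m^{\ell+1}$ annihilates all morphisms.
\end{theorem}

For an ordinary $D$-fold point we have $\sigma = n(D-2)$, so $\ell = \lfloor \sigma/2 \rfloor$. For homogeneous $W$ the bound of \cite{bfk} is $2\sigma+1$. Our value is attained by the Fermat polynomials of even degree (Example \ref{ex:fermat}). For an ordinary $D$-fold point of a plane curve, $\m^{\ell+1} = \m^{D-1}$ defines the conductor, in agreement with Esentepe's theorem \cite{esentepe}.

\subsubsection{Composition in $\LG_k$}

Let $k$ be a field of characteristic zero, and let $W$ and $U$ be potentials in $n$ and $p$ variables. The category $\LG_k(W,U)$ is the idempotent completion of the singularity category of the hypersurface $U = W$. By Theorem \ref{thm:main} there is a single $1$-morphism $G: W \to U$ from which every $1$-morphism $W \to U$ is built with at most $2(n+p)+2$ cones. This applies to every composite $W \to V \to U$, and neither $G$ nor the bound depends on $V$.

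\subsubsection{Finite-dimensional algebras}

For every ideal $I \subseteq k[x_1,\ldots,x_n]$ of finite colength, with $k$ perfect, the derived category of $k[x]/I$ has dimension less than $2n(2n+3)$. For an artinian local complete intersection $k[x]/(f_1,\ldots,f_n)$ with $f_i \in (x)^2$, the stable module category has dimension at most $4n$. It has dimension at least $n-1$ by \cite{biko}, so the order of growth is determined.

\section{Background}\label{sec:background}

Throughout $k$ is a perfect field, and schemes are separated and of finite type over $k$ unless we say otherwise.

\subsection{Generation}

\begin{definition}
Let $G$ be an object of a triangulated category $\cT$. Write $\langle G \rangle_1$ for the summands of finite sums of shifts of $G$. Write $\langle G \rangle_{d+1}$ for the summands of extensions of an object of $\langle G \rangle_d$ and an object of $\langle G \rangle_1$. The \emph{dimension} $\dim \cT$ is the least $d$ such that $\cT = \langle G \rangle_{d+1}$ for some $G$.
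\end{definition}

We use the following facts from \cite{rouquier}.
\begin{itemize}
\item[(G1)] An extension of objects of $\langle G \rangle_a$ and $\langle G \rangle_b$ lies in $\langle G \rangle_{a+b}$.
\item[(G2)] If $F: \cT \to \cT'$ is exact and every object of $\cT'$ is a summand of an object in the image of $F$, then $\dim \cT' \le \dim \cT$.
\item[(G3)] If $Z$ is smooth and quasi-projective then $\dim \Db(Z) \le 2 \dim Z$ \cite[Proposition 7.9]{rouquier}.
\item[(G4)] Call a morphism \emph{$G$-ghost} if it induces zero on $\Hom(G[i],-)$ for all $i$. A composite of $d$ such morphisms with source in $\langle G \rangle_d$ is zero.
\end{itemize}

\subsection{Alterations}

It is convenient to allow slightly more ambient spaces than in Theorem \ref{thm:main}.

\begin{setup}\label{setup}
$M$ is a smooth irreducible quasi-projective variety of dimension $n \ge 1$. If $\operatorname{char} k > 0$ then $M = \Spec(A) \times \mathbb{P}^r$ for some $r \ge 0$. The closed subscheme $X \subseteq M$ is neither empty nor equal to $M$.
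\end{setup}

\begin{lemma}\label{lem:alteration}
There is a proper surjection $\pi: Y \to M$, with $Y$ smooth, irreducible, quasi-projective and of dimension $n$, such that
\begin{itemize}
\item[(i)] the scheme-theoretic preimage of $X$ is a divisor $E = E_1 + \cdots + E_L$, where the $E_i$ are smooth and not necessarily distinct;
\item[(ii)] the map $\cO_M \to \dR\pi_* \cO_Y$ is a split monomorphism in the derived category.
\end{itemize}
\end{lemma}
\begin{proof}
In characteristic zero take a principalisation of the ideal of $X$ \cite{hironaka}. Then the map in (ii) is an isomorphism.

In characteristic $p$, blow up $X$ and apply de Jong's theorem \cite[Theorem 4.1]{dejong} to the blow-up and its exceptional divisor. This gives an alteration satisfying (i). By Bhatt's theorem \cite[Theorem 1.4]{bhatt}, condition (ii) holds for all proper surjections onto a noetherian $\mathbb{F}_p$-scheme as soon as it holds for all finite surjections. So let $g: Y' \to M$ be finite and surjective. A regular $\mathbb{F}_p$-algebra is a direct summand of every finite extension \cite{hochster}, which settles the case $r = 0$. For $r > 0$ apply this to the finite graded extension
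\[
A[p_0,\ldots,p_r] \subseteq \bigoplus_{j \ge 0} H^0\big(Y', g^*\cO(j)\big)\,.
\]
The degree zero component of a splitting is again a splitting, and it sheafifies to a splitting of $\cO_M \to g_* \cO_{Y'}$.
\end{proof}

\subsection{Matrix factorisations}\label{sec:mfbackground}

Here and in Section \ref{sec:mf}, $k$ is algebraically closed of characteristic zero, $R = k[[x_1,\ldots,x_n]]$, and $W \in \m^2$ has an isolated critical point. We write $\partial_i = \partial/\partial x_i$. The homotopy category of all matrix factorisations of $W$ is $\HMF(R,W)$, and $\hmf(R,W)$ is the subcategory of those of finite rank.

The functor $X \mapsto \coker(d_X: X^1 \to X^0)$ identifies $\hmf(R,W)$ with the stable category of maximal Cohen-Macaulay $R/(W)$-modules, and so with the singularity category. On this category the second syzygy functor is isomorphic to the identity \cite{eisenbud,yoshino}. Every object is isomorphic to a \emph{reduced} one, whose differential has entries in $\m$. For reduced $X$ there is a natural isomorphism \cite{dyckerhoff}
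\begin{equation}\label{eq:kstab}
\Hom^*(X, \ks) \cong \Hom_k(X \otimes_R k, k)\,.
\end{equation}

The Kapustin-Li trace of a closed homogeneous endomorphism $\phi$ of $X$ is, up to sign,
\[
\Tr(\phi) = \Res \left[ \frac{\str\big( \phi\, \partial_1(d_X) \cdots \partial_n(d_X) \big)\, dx}{\partial_1 W, \ldots, \partial_n W} \right].
\]
It depends only on the homotopy class of $\phi$, it is cyclic up to sign, and the pairing $(f,\psi) \mapsto \Tr(f\psi)$ between $\Hom(Y,X)$ and $\Hom(X,Y[n])$ is nondegenerate \cite{residues,kapli}.

\section{The upper bound}\label{sec:upper}

\begin{strat}
The proof of Theorem \ref{thm:main} has three steps.
\begin{itemize}
\item[1)] Dimension descends along proper maps which split the structure sheaf (Section \ref{sec:descent}).
\item[2)] A sum of smooth divisors in a smooth $n$-fold has derived category of dimension at most $2n+2$ (Section \ref{sec:snc}).
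\item[3)] Every coherent sheaf on $X$ is a summand of an iterated extension of $n$ objects pushed forward from such a divisor (Section \ref{sec:proof}).
\end{itemize}
\end{strat}

\subsection{Descent}\label{sec:descent}

The following argument is well known.

\begin{lemma}\label{lem:descent}
Let $f: T \to S$ be proper, and suppose that $\cO_S \to \dR f_* \cO_T$ is a split monomorphism. Then $\dim \Db(S) \le \dim \Db(T)$.
\end{lemma}
\begin{proof}
Let $F \in \Db(S)$. By the projection formula, the unit $F \to \dR f_* \dL f^* F$ has a retraction $\rho$. The functor $\dR f_*$ has finite cohomological dimension. So for $m \gg 0$ the cohomology of $\dR f_* \tau_{< -m} \dL f^* F$ lies strictly below that of $F$, and this complex has no nonzero map to $F$. Hence $\rho$ factors through $\dR f_* \tau_{\ge -m} \dL f^* F$, which therefore contains $F$ as a summand. Since $\tau_{\ge -m} \dL f^* F$ lies in $\Db(T)$, we conclude by (G2).
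\end{proof}

\subsection{Sums of smooth divisors}\label{sec:snc}

\begin{proposition}\label{prop:snc}
Let $Y$ be smooth, irreducible and quasi-projective of dimension $n$. Let $E = E_1 + \cdots + E_L$, where the $E_i$ are smooth divisors, not necessarily distinct. Then $\dim \Db(E) \le 2n+2$.
\end{proposition}

Let $Z_0$ be the blow-up of $Y \times \mathbb{A}^1$ along $E \times \{0\}$. We divide the proof into two lemmas. The first is the part of Orlov's blow-up formula that we need.

\begin{lemma}\label{lem:blowup}
$\dim \Db(E) \le \dim \Db(Z_0)$.
\end{lemma}
\begin{proof}
The centre of the blow-up is locally defined by a regular sequence of length two. So the exceptional divisor $j: P \to Z_0$ is a $\mathbb{P}^1$-bundle $p: P \to E$, and $\cO_P(-P) = \cO_p(1)$. Since $P$ is a Cartier divisor, $\dL j^*$ preserves boundedness. We therefore have an exact functor
\[
\Psi: \Db(Z_0) \lto \Db(E)\,, \qquad \Psi(B) = \dR p_*\big( \dL j^* B \otimes \cO_p(-1) \big)\,.
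\]
For $F \in \Db(E)$ there is the standard triangle
\[
p^*F \otimes \cO_p(1)[1] \lto \dL j^* j_* p^* F \lto p^* F\,.
\]
Twist by $\cO_p(-1)$ and apply $\dR p_*$. As $\dR p_* \cO_p(-1) = 0$ and $\dR p_* \cO_P = \cO_E$, this gives $\Psi(j_* p^* F) \cong F[1]$. Now use (G2).
\end{proof}

\begin{lemma}\label{lem:resolution}
There is a smooth quasi-projective variety $Z$ of dimension $n+1$ and a proper morphism $\rho: Z \to Z_0$ with $\dR \rho_* \cO_Z = \cO_{Z_0}$.
\end{lemma}
\begin{proof}
Put $B_0 = Y \times \mathbb{A}^1$ and $Y_0 = Y \times \{0\}$. For $1 \le i \le L$, let $B_i$ be the blow-up of $B_{i-1}$ along the smooth centre $E_i \subset Y_{i-1}$, and let $Y_i \cong Y$ be the strict transform of $Y_{i-1}$. Each $B_i$ is smooth and quasi-projective.

Let $C_i \subseteq \cO_{B_{i-1}}$ be the ideal of $E_i \subset Y_{i-1}$. Let $I_i \subseteq \cO_{B_i}$ be the ideal of $E_{i+1} + \cdots + E_L \subset Y_i$, and let $Z_i$ be the blow-up of $B_i$ along $I_i$. For $i = 0$ this agrees with the earlier definition, and $Z_L = B_L$. We will take $Z = Z_L$.

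Work locally on $Y$, where $E_i$ has equation $f_i$, and put $g_i = f_{i+1} \cdots f_L$. By induction, a neighbourhood of $Y_i$ in $B_i$ is $Y \times \mathbb{A}^1$ with a coordinate $u_i$ satisfying $u_{i-1} = f_i u_i$. In these coordinates
\[
C_i = (u_{i-1}, f_i)\,, \qquad I_i = (u_i, g_i)\,.
\]

\emph{Each $Z_i$ is normal.} Away from the centre, $Z_i$ agrees with $B_i$. Over the centre it is covered by the smooth chart $u_i = g_i s$ and the hypersurface $u_i v = g_i$. The singular locus of this hypersurface lies in $u_i = v = g_i = 0$, which has codimension at least two. Serre's criterion applies.

\emph{$Z_i$ is the blow-up of $Z_{i-1}$ along $C_i \cO_{Z_{i-1}}$.} On the chart $u_{i-1} = f_i u_i$ of $B_i$, the ideal $I_{i-1} = (u_{i-1}, f_i g_i)$ pulls back to $f_i \cdot (u_i, g_i)$. On the other chart, $f_i = u_{i-1} b$, both $I_{i-1}$ and $C_i$ pull back to $(u_{i-1})$, while $I_i$ is the unit ideal. Hence
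\[
I_{i-1} \cO_{B_i} = (C_i \cO_{B_i}) \cdot I_i\,,
\]
and the first factor is invertible. So $Z_i$ is the blow-up of $B_{i-1}$ along $C_i I_{i-1}$, which proves the claim.

Let $\rho_i: Z_i \to Z_{i-1}$ be this blow-up. It is proper and birational onto a normal variety, so $\rho_{i*} \cO = \cO$. Since $C_i$ is locally generated by two elements, $Z_i$ is locally a closed subscheme of $Z_{i-1} \times \mathbb{P}^1$. For the projection from $Z_{i-1} \times \mathbb{P}^1$, the functors $R^q$ vanish on coherent sheaves for $q \ge 2$. Thus $R^1$ is right exact, and it vanishes on the structure sheaf. It follows that $R^q \rho_{i*} \cO = 0$ for all $q > 0$. Take $\rho$ to be the composite of the $\rho_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:snc}]
By Lemmas \ref{lem:blowup}, \ref{lem:resolution} and \ref{lem:descent}, followed by (G3),
\[
\dim \Db(E) \le \dim \Db(Z_0) \le \dim \Db(Z) \le 2(n+1)\,. \qedhere
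\]
\end{proof}

\subsection{Arbitrary subschemes}\label{sec:proof}

We now work in Setup \ref{setup}. Choose $\pi: Y \to M$ as in Lemma \ref{lem:alteration}, and write $\pi_E: E \to X$ for its restriction.

In general $\cO_X \to \dR \pi_{E*} \cO_E$ does not split, and it need not even be injective on cohomology sheaves. So Lemma \ref{lem:descent} does not apply. Instead we form the derived pullback over $M$, and keep track of the action of $\cO_X$ on it.

\begin{proposition}\label{prop:layers}
Every coherent sheaf $N$ on $X$ is a direct summand in $\Db(X)$ of an iterated extension of the $n$ objects
\[
\dR \pi_{E*}(T_i)[i]\,, \qquad 0 \le i \le n-1\,,
\]
where $T_i = L_i \pi^* N$ is a coherent sheaf on $E$.
\end{proposition}
\begin{proof}
Regard $\cO_X$ as a sheaf of rings on $M$, and $\pi^{-1} \cO_X$ as a sheaf of rings on $Y$. By resolving the second argument by flat modules, we obtain exact functors
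\[
N \otimes^{\dL}_{\cO_M} - : D(\cO_M) \lto D(\cO_X)\,, \qquad
\pi^{-1} N \otimes^{\dL}_{\pi^{-1}\cO_M} - : D(\pi^{-1}\cO_M) \lto D(\pi^{-1} \cO_X)
\]
between derived categories of all sheaves of modules. Put
\[
\mathcal{N} = \pi^{-1} N \otimes^{\dL}_{\pi^{-1} \cO_M} \cO_Y \in D(\pi^{-1} \cO_X)\,.
\]
The counit $\pi^{-1} \dR \pi_* \cO_Y \to \cO_Y$ gives, by adjunction, a morphism in $D(\cO_X)$
\begin{equation}\label{eq:projection}
N \otimes^{\dL}_{\cO_M} \dR \pi_* \cO_Y \lto \dR \pi_* \mathcal{N}\,.
\end{equation}
After restricting scalars to $\cO_M$, this is the isomorphism of the projection formula. So \eqref{eq:projection} is an isomorphism in $D(\cO_X)$. By Lemma \ref{lem:alteration}(ii), its source contains $N$ as a direct summand in $D(\cO_X)$.

The cohomology sheaf of $\mathcal{N}$ in degree $-i$ is the coherent $\cO_Y$-module $T_i = L_i \pi^* N$. The actions of $\pi^{-1} \cO_M$ on $T_i$ through the two tensor factors agree. This has two consequences: the ideal of $X$ kills $T_i$, so that $T_i$ is a coherent sheaf on $E$, and the $\pi^{-1} \cO_X$-module structure on $T_i$ is the one induced by $\pi_E$.

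Locally on $M$, the sheaf $N$ has a free resolution of length at most $n$. Hence $T_i = 0$ for $i > n$, and $T_n$ is locally a subsheaf of a free $\cO_Y$-module. As $T_n$ is supported on $E$, it vanishes too.

The canonical truncations in $D(\pi^{-1} \cO_X)$ therefore present $\mathcal{N}$ as an iterated extension of $T_0, T_1[1], \ldots, T_{n-1}[n-1]$. Apply $\dR \pi_*$. All the resulting objects have bounded coherent cohomology, and such objects form a full subcategory of $D(\cO_X)$ equivalent to $\Db(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $X = \emptyset$ is trivial and the case $X = M$ follows from (G3). We prove the first two bounds in the generality of Setup \ref{setup}.

\emph{The general bound.} By Proposition \ref{prop:snc} there is an object $G$ with $\Db(E) = \langle G \rangle_{2n+3}$. Put $G' = \dR \pi_{E*} G$. By Proposition \ref{prop:layers} and (G1), every coherent sheaf on $X$ lies in $\langle G' \rangle_{n(2n+3)}$. In a bounded complex of coherent sheaves, both the subcomplex of cycles and the quotient by it have zero differential, so each is a finite sum of shifted sheaves. Therefore $\Db(X) = \langle G' \rangle_{2n(2n+3)}$.

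\emph{Divisors.} If $X$ is a Cartier divisor then $X$ and $Y$ are Tor-independent over $M$. Thus $\dR \pi_{E*} \cO_E \cong \cO_X \otimes^{\dL}_{\cO_M} \dR \pi_* \cO_Y$, and the map from $\cO_X$ to this complex splits. Lemma \ref{lem:descent} and Proposition \ref{prop:snc} give $\dim \Db(X) \le 2n+2$.

\emph{Complete intersections.} Let $X$ be defined by the regular sequence $f_1,\ldots,f_c$, and let $H \subset M \times \mathbb{P}^{c-1}$ be the divisor $\sum_i p_i f_i = 0$. Orlov shows in \cite[Section 2]{orlov2} that pulling back to $X \times \mathbb{P}^{c-1}$ and pushing forward to $H$ is a fully faithful functor $\Db(X) \to \Db(H)$ which has a right adjoint. This adjoint is essentially surjective. The variety $M \times \mathbb{P}^{c-1}$ satisfies Setup \ref{setup}, so (G2) and the previous case give
\[
\dim \Db(X) \le \dim \Db(H) \le 2(n+c-1)+2\,. \qedhere
\]
\end{proof}

\begin{remark}
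We do not know whether the general bound can be made linear in $n$. For isolated hypersurface singularities we also leave a gap between $n-1$ and $2n+2$. Orlov's conjecture \cite{orlov3} that $\dim \Db(Z) = \dim Z$ for smooth quasi-projective $Z$ would reduce $2n+2$ to $n+1$.
\end{remark}

\section{Generation of matrix factorisations}\label{sec:mf}

The notation is that of Section \ref{sec:mfbackground}.

\subsection{The lower bound}

We use ghost maps coming from a family of modules, a method due to Oppermann \cite{oppermann}; see also \cite{biko}.

\begin{proposition}\label{prop:lower}
If $1 \le j \le n$ and $W \in \m^{2j}$, then $\dim \hmf(R,W) \ge j-1$.
\end{proposition}
\begin{proof}
We may assume $j \ge 2$. In $R[s] = R[s_2,\ldots,s_j]$ put
\[
t_1 = x_1^j\,, \qquad t_i = x_i - s_i x_1 \quad (2 \le i \le j)\,, \qquad t_i = x_i \quad (i > j)\,.
\]
Then $R[s]/(t) \cong k[s][x_1]/(x_1^j)$, and $(t)$ contains $\m^j$. So we can write $W = \sum_i t_i w_i$ with $w_i \in \m^j R[s]$. Consider the Koszul matrix factorisation
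\[
K = R[s] \otimes_k \textstyle\bigwedge(\theta_1,\ldots,\theta_n)\,, \qquad d_K = \sum_i \big( t_i \theta_i^* + w_i \theta_i \big)\,.
\]
We view it as an object of $\HMF(R,W)$ with an action of $k[s]$.

Let $G$ be any finite rank matrix factorisation. The module $H = \Hom^*(G,K)$ is finitely generated over $R[s]$. It is killed by the $t_i$, which act null-homotopically on $K$, so it is finitely generated over $k[s]$. Choose a point $p \in k^{j-1}$ at which $H$ is free. Let $O$ be the local ring of $k[s]$ at $p$, and put $r_i = s_i - p_i$. Define
\[
K_1 = K \otimes_{k[s]} O\,, \qquad K_i = \operatorname{cone}\big( r_i: K_{i-1} \lto K_{i-1} \big) \quad (2 \le i \le j)\,.
\]
By induction, $\Hom^*(G,K_{i-1})$ is the quotient of $H \otimes O$ by $r_2,\ldots,r_{i-1}$, and $r_i$ acts injectively on it. So each map $K_i \to K_{i-1}[1]$ is $G$-ghost. Let $\gamma: K_j \to K_1[j-1]$ be the composite of these $j-1$ maps.

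The object $K_j$ is the tensor product of $K_1$ with the Koszul complex on $r_2,\ldots,r_j$. The cone of the map $K_j \to K_1/(r)K_1$ is the totalisation of a finite exact sequence of matrix factorisations which are free over $R$, so it is contractible. Thus $K_j$ is homotopy equivalent to a finite rank factorisation.

It remains to show that $\gamma \neq 0$. Let $A = k[x_1]/(x_1^j)$, viewed as the quotient of $R$ by the $t_i$ evaluated at $s = p$. Since $\m^j A = 0$, both $W$ and the $w_i$ vanish in $A \otimes_k O$. So $K_j \otimes_R A$ is a Koszul complex over $A \otimes_k O$ on odd generators $\theta_1,\ldots,\theta_n$ and $\eta_2,\ldots,\eta_j$, where
\[
d\theta_i = -r_i x_1\,, \qquad d\eta_i = r_i \qquad (2 \le i \le j)\,,
\]
and the other $\theta_i$ are cycles. The map $\gamma \otimes A$ extracts the coefficient of $\eta_2 \cdots \eta_j$. It therefore sends the cycle
\[
(\theta_2 + x_1 \eta_2) \cdots (\theta_j + x_1 \eta_j)
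\]
to $\pm x_1^{j-1}$. This is not a boundary in $K_1 \otimes_R A$, because all boundaries have coefficients in the ideal $(r_2,\ldots,r_j)$. Hence $\gamma$ is not null-homotopic, and $K_j \notin \langle G \rangle_{j-1}$ by (G4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mf}]
The lower bound is Proposition \ref{prop:lower}. For the upper bound, finite determinacy lets us assume that $W$ is a polynomial. Let $S$ be the local ring of $k[x]/(W)$ at the origin. The functor from $\Db(k[x]/(W))$ to the singularity category of $S$ is essentially surjective. Since the singularity is isolated, every object in the singularity category of the completion of $S$ is a summand of an object coming from $S$ \cite[Appendix A]{kmv}. So (G2) and Theorem \ref{thm:main} give $\dim \hmf(R,W) \le 2n+2$.

Now let $R = k[[x,y]]$, with coordinates chosen so that $W(0,y) \neq 0$. By Puiseux's theorem there is an $N$ such that $W' = W(x^N,y)$ is a unit times a product of distinct factors $y - \alpha_i(x)$, with $\alpha_i \in x\,k[[x]]$. A reduced plane curve singularity whose branches are all smooth has a cluster tilting object $T$ in its stable category \cite{bikr}. Every object is then the cone of a map between objects of $\langle T \rangle_1$, so $\dim \hmf(R,W') \le 1$.

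Pulling a factorisation $X$ of $W$ back along $x \mapsto x^N$ and pushing it forward again gives $X^{\oplus N}$. Hence $\dim \hmf(R,W) \le 1$ by (G2). Finally, the dimension is zero exactly when there are finitely many indecomposable objects, and this happens exactly when $W$ is simple \cite{yoshino}.
\end{proof}

\subsection{The residue field}

Theorem \ref{thm:residue} follows from a vanishing property of the Kapustin-Li trace. The numerator of the trace does not obviously vanish to high order, since $d_X$ may have entries of low order. We will show that it does so after $X$ is replaced by a suitable homotopy equivalent factorisation.

Give $x_i$ a positive integer weight $q_i$. Let $R_{\ge j}$ be the ideal of series of weighted order at least $j$, so that $R_{\ge j} = R$ for $j \le 0$. Suppose that $W \in R_{\ge 2a}$ for an integer $a > 0$, and put $c = \sum_i (a - q_i)$.

\begin{proposition}\label{prop:trace}
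Let $e \ge 0$ be an integer with $R_{\ge e+c} \subseteq (\partial_1 W, \ldots, \partial_n W)$. Then $\Tr(\phi) = 0$ for every closed homogeneous endomorphism $\phi$ of a finite rank factorisation $X$ whose entries lie in $R_{\ge e}$.
\end{proposition}
\begin{proof}
The supertrace in the definition of $\Tr(\phi)$ vanishes unless $\phi$ has the parity of $n$. Suppose first that $n$ and $\phi$ are even. Consider the extended Rees algebra
\[
\mathcal{R} = \bigoplus_{j \in \mathbb{Z}} R_{\ge j}\, t^{-j} = R\big[t,\, x_1 t^{-q_1}, \ldots, x_n t^{-q_n}\big]\,,
\]
graded with $\deg t = -1$. It has a unique maximal homogeneous ideal. It is regular, because $\mathcal{R}/(t)$ is a polynomial ring and $\mathcal{R}[t^{-1}] = R[t^{\pm 1}]$. The element $w = W t^{-2a}$ has degree $2a$.

Let $N = \coker(d_X: X^1 \to X^0)$, and form the finitely generated graded $\mathcal{R}/(w)$-module
\[
\mathcal{N} = \bigoplus_{j \in \mathbb{Z}} (R_{\ge j} N)\, t^{-j}\,.
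\]
Since $\phi(N) \subseteq R_{\ge e} N$, the map $t^{-e} \phi$ is an endomorphism of $\mathcal{N}$ of degree $e$. Choose a graded free resolution of $\mathcal{N}$ over $\mathcal{R}/(w)$. For $r \gg 0$ the $2r$-th syzygy is maximal Cohen-Macaulay, so it is the cokernel of a finite rank graded matrix factorisation of $w$. After shifting the grading of the odd part, we may assume that the differential has degree $a$. The endomorphism $t^{-e} \phi$ lifts to the resolution, and so to a closed even endomorphism of this factorisation of degree $e$.

Setting $t = 1$ is an exact functor on graded modules. It takes $\mathcal{R}$ to $R$, and it takes $\mathcal{N}$ to $N$. We obtain a factorisation $P$ of $W$ with an endomorphism $\psi$, representing the $2r$-th syzygy of the pair $(N,\phi)$. By periodicity $(P,\psi) \cong (X,\phi)$ in the homotopy category, so $\Tr(\phi) = \Tr(\psi)$.

Let $\nu_\alpha$ be the degrees of a homogeneous basis of the graded factorisation. In the corresponding basis of $P$ we have
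\[
\psi_{\alpha\beta} \in R_{\ge e + \nu_\beta - \nu_\alpha}\,, \qquad \partial_i(d_P)_{\alpha\beta} \in R_{\ge a - q_i + \nu_\beta - \nu_\alpha}\,.
\]
The $\nu$'s cancel in the diagonal entries of a product. Therefore
\[
\str\big( \psi\, \partial_1(d_P) \cdots \partial_n(d_P) \big) \in R_{\ge e+c}\,.
\]
This element lies in the Jacobi ideal, so its residue is zero.

Suppose now that $n$ and $\phi$ are odd. Add a variable $z$ of weight $a$ and replace $W$ by $W + z^2$. This changes neither $c$ nor the Jacobi algebra, and the hypothesis on $e$ still holds. Let $Z$ be the factorisation of $z^2$ on $k[[z]] \otimes \bigwedge(\theta)$ with differential $z(\theta + \theta^*)$. It has the closed odd endomorphism $\chi = \theta - \theta^*$, and $\str(\chi\, \partial_z d_Z) = -2$. So $\phi \otimes \chi$ is a closed even endomorphism of $X \otimes Z$ with entries in $R_{\ge e}$, and $\Tr(\phi \otimes \chi) = \pm \Tr(\phi)$. The even case applies.
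\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:residue}]
Take $q_i = 2$ and $a = D$, so that $c = n(D-2)$. Put $e = 2(\ell+1)$. Then $R_{\ge e} = \m^{\ell+1}$ and $R_{\ge e+c} = \m^{\sigma+1}$. By Proposition \ref{prop:trace}, the trace vanishes on all closed endomorphisms with entries in $\m^{\ell+1}$.

Let $X = Y_0$ be reduced. Inductively choose triangles
\[
Y_{i+1} \lto Y_i \lto T_i
\]
with $Y_{i+1}$ reduced and $T_i$ a finite sum of shifts of $\ks$, such that every map from $Y_i$ to a shift of $\ks$ factors through $T_i$. This is possible because morphism spaces are finite-dimensional. The map $Y_{i+1} \to Y_i$ induces zero on $\Hom^*(-,\ks)$, so by \eqref{eq:kstab} its entries lie in $\m$.

The composite $f: Y_{\ell+1} \to X$ therefore has entries in $\m^{\ell+1}$, and its cone lies in $\langle \ks \rangle_{\ell+1}$. For every $\psi: X \to Y_{\ell+1}[n]$, the entries of $f\psi$ also lie in $\m^{\ell+1}$, so $\Tr(f\psi) = 0$. By nondegeneracy $f$ is null-homotopic. Hence $X$ is a summand of the cone of $f$, and $X \in \langle \ks \rangle_{\ell+1}$.

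Multiplication by an element of $\m$ is $\ks$-ghost, so the statement about annihilation follows from (G4).
\end{proof}

\begin{remark}
Let $W$ be weighted homogeneous of degree $2a$. Its Jacobi algebra has socle in degree $2c$, so Proposition \ref{prop:trace} applies with $e = c+1$. If $g \in R_{\ge c+1}$ then $\Tr(g\phi) = 0$ for all $\phi$, and so $g$ acts null-homotopically on every finite rank matrix factorisation. Thus the part of the Jacobi algebra above the middle degree acts as zero on all the Hom-complexes computed by the cut in \cite[Section 4.5]{cut}.
\end{remark}

\subsection{Example: Fermat polynomials}

\begin{example}\label{ex:fermat}
Let $W = x_1^{2b} + \cdots + x_n^{2b}$. Then $\sigma = 2n(b-1)$ and $\ell = n(b-1)$. Let $X$ be the tensor product of the rank one factorisations $x_i^b \cdot x_i^b$. Every null-homotopic endomorphism of $X$ has entries in $(x_1^b,\ldots,x_n^b)$. So the monomial $(x_1 \cdots x_n)^{b-1}$, which has degree $\ell$, acts nontrivially on $X$. By (G4), $X \notin \langle \ks \rangle_\ell$, and both statements of Theorem \ref{thm:residue} are sharp.

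The generator $\ks$ thus needs exactly $n(b-1)$ cones, a number which grows without bound with the degree. By Theorem \ref{thm:mf} there is another generator which needs at most $2n+2$.
\end{example}

\end{document}
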